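\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathfrak{k}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[chapter]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}

\begin{document}

\title{Reeb orbits at infinity and fundamental groups of manifolds with affine cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\chapter{Introduction}

By a well-known theorem of Cheeger and Gromoll \cite{CG}, the fundamental group of a closed manifold of nonnegative sectional curvature is virtually abelian, i.e.\ it has an abelian subgroup of finite index. Wilking \cite{W} showed that all finitely generated virtually abelian groups occur. The basic examples of such manifolds have a second property, of a quite different nature: their cotangent bundles are symplectomorphic to smooth complex affine varieties. For a sphere the variety is the affine quadric, for a torus it is $(\C^*)^n$, and for a compact Lie group it is the complexified group.

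The problem of deciding which cotangent bundles are affine in this sense goes back to Seidel \cite{Se} and McLean \cite{M1,M2}. It is a symplectic counterpart of Totaro's problem on complexifications of nonnegatively curved manifolds \cite{To}. It also has a contact version, since an affine variety meets a large sphere in a contact manifold, called its \emph{boundary at infinity}. So for a closed connected manifold $Q$ of dimension $n\geq 2$, not necessarily orientable, we consider two conditions:

\begin{itemize}
\item[(S)] $T^*Q$ is symplectomorphic to a smooth affine variety $A$.
\item[(C)] The unit cotangent bundle $S^*Q$ is contactomorphic to the boundary at infinity of a smooth affine variety $A$.
\end{itemize}

The known symplectic obstructions are growth rates. McLean proved that, for an affine variety, symplectic homology \cite{M1} and wrapped Floer cohomology \cite{M2} grow at most polynomially. Under (S) this forces $\pi_1(Q)$ to have polynomial growth, so it is virtually \emph{nilpotent} by Gromov's theorem \cite{Gr}. As far as we know, the growth bound has remained the strongest symplectic restriction on $\pi_1(Q)$. It leaves open whether the conclusion of Cheeger and Gromoll holds.

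We show that it does, and thereby settle the part of the problem which concerns the fundamental group.

\begin{Th}[the main theorem]\label{main}
If $Q$ satisfies \textup{(S)} or \textup{(C)}, then $\pi_1(Q)$ is virtually abelian.
\end{Th}

The abelian subgroup has a geometric meaning. We compactify $A$ by a divisor $D$ with simple normal crossings. The subgroup is then generated by the small loops around the components of $D$ which pass through \emph{one} suitable point. No further restriction on the group is possible:

\begin{Th}\label{converse}
Every finitely generated virtually abelian group is the fundamental group of a closed manifold satisfying both \textup{(S)} and \textup{(C)}.
\end{Th}

Thus (S), (C) and nonnegative curvature single out the same class of groups. We do not classify the manifolds themselves.

The idea of the proof is as follows. On $A\subset\C^N$ we use the function $\varphi=\log(1+|z|^2)$ and the Fubini--Study metric. This function has no critical points at infinity in a very strong sense: its gradient grows exponentially with $\varphi$. This has two consequences. First, the gradient flow reaches $D$ in bounded time. So the level sets of $\varphi$, placed in $T^*Q$, stay in one compact set. Floer theory then gives on each of them a Reeb trajectory in any prescribed homotopy class, with a bound on the action that does not depend on the level. Second, the Reeb flow has speed $1/|\nabla\varphi|$. On a high level the trajectory is therefore very short in the compactification, and it stays in a small polydisc. The complement of $D$ in such a polydisc has abelian fundamental group.

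We pass from this local commutativity to the whole group in two ways.

1. Under (C) we use Reeb chords. They show that $\pi_1(Q)$ is a finite union of cosets of abelian subgroups, and a lemma of B.~H.~Neumann finishes the proof. No growth estimate is involved. Covering a fundamental group by cosets in this way is an idea that appears in Taimanov's work on analytically integrable geodesic flows \cite{Ta}.

2. Under (S) the cotangent fibres need not be adapted to the geometry of $A$ at infinity, so we use closed orbits. They show that finitely many abelian subgroups meet all conjugacy classes. We combine this with the theorems of McLean and Gromov.

That $\varphi$ has no critical points near $D$ is in \cite[Section 4b]{Se}. Deformations of the symplectic structure after which the periodic orbits wind around the strata of $D$ were constructed in \cite{M1} and used in \cite{GP}. Our statement on closed orbits is a soft version of that picture, and we do not need those normal forms.

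Chapter 2 deals with Reeb trajectories on an arbitrary affine variety. In Chapter 3 we apply the results to cotangent bundles. We end with examples which neither smooth topology nor the growth bound rules out:

\begin{Th}\label{example}
Let $N_e$ be the oriented circle bundle over the $2$-torus with Euler number $e\neq0$, and let $Q=N_e\times S^m$ with $m\geq2$. Then $T^*Q$ is diffeomorphic to a smooth affine variety, but $Q$ satisfies neither \textup{(S)} nor \textup{(C)}.
\end{Th}

\chapter{Reeb flows at infinity of an affine variety}

\section{Basic definitions and the symplectic structure of an affine variety}

\begin{Def}
A \emph{Liouville domain} is a compact manifold $W$ with a $1$-form $\theta$ such that $d\theta$ is symplectic and the \emph{Liouville field} $Z$, defined by $\iota_Zd\theta=\theta$, points outwards along $\partial W$. Its \emph{completion} $\widehat W$ is obtained by attaching $[1,\infty)\times\partial W$ with the form $r\,\theta|_{\partial W}$.
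\end{Def}

The restriction of $\theta$ to $\partial W$ is a contact form. Its \emph{Reeb field} spans the kernel of $d\theta|_{\partial W}$ and is normalized so that $\theta$ takes the value $1$ on it. The \emph{action} of a Reeb trajectory is the time it takes. A deformation of Liouville domains changes neither the contact boundary nor the completion, up to contactomorphism and symplectomorphism respectively \cite[Chapter 11]{CE}.

From now on $A$ is a smooth connected complex affine variety, with complex structure $J$. We write $d^c\rho=d\rho\circ J$. If $\rho$ is strictly plurisubharmonic and $\theta=-d^c\rho$, then $d\theta$ is a K\"ahler form. In the corresponding metric, the Liouville field and the Reeb field of a regular level set are
\begin{equation}\label{fields}
Z=\nabla\rho,\qquad \mathrm{Reeb}=J\nabla\rho/|\nabla\rho|^2 .
\end{equation}
Indeed, $\iota_{\nabla\rho}d\theta=\theta$, $\iota_{J\nabla\rho}d\theta=-d\rho$ and $\theta(J\nabla\rho)=|\nabla\rho|^2$.

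\begin{Def}
A smooth strictly plurisubharmonic function $\rho$ on $A$ is \emph{admissible} if it tends to $+\infty$ at infinity and one of $\rho$, $e^\rho$ is semialgebraic.
\end{Def}

The following fact is standard.

\begin{Lem}\label{indep}
For admissible $\rho$ and large $R$, the Liouville domain $(\{\rho\leq R\},-d^c\rho)$ is independent of $\rho$ and $R$ up to deformation.
\end{Lem}

\begin{proof}
Let $\rho_0,\rho_1$ be admissible and put $\rho_t=(1-t)\rho_0+t\rho_1$. The set of points where $d\rho_t=0$ for some $t\in[0,1]$ does not change if we replace $\rho_i$ by $e^{\rho_i}$, so it is semialgebraic. If it were unbounded, the curve selection lemma would give a semialgebraic curve in it going to infinity. Along this curve both $\rho_0$ and $\rho_1$ eventually have positive derivative, which is a contradiction. So for large $R$ the sets $\{\rho_t\leq R\}$ form a family of Liouville domains depending smoothly on $t$ and $R$.
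\end{proof}

For a closed embedding $A\subset\C^N$ and $\rho=|z|^2/4$, the completion of this domain is $A$ with the symplectic form induced from $\C^N$ \cite[Lemma 2.1]{M1}. Its boundary is the boundary at infinity. These are the structures meant in (S) and (C), and by the lemma we may compute them with any admissible function.

We now make a convenient choice. By resolution of singularities, $A=X\setminus D$, where $X\subset\C P^N$ is smooth and projective, $D=\bigcup D_i$ has simple normal crossings, and the hyperplane at infinity cuts out a divisor $\sum a_iD_i$ with all $a_i\geq1$ (cf.\ \cite[Section 4b]{Se}). On $A\subset\C^N$ put
$$\varphi=\log(1+|z|^2),\qquad \theta=-d^c\varphi,\qquad \Sigma_R=\varphi^{-1}(R).$$
The form $d\theta$ is a positive multiple of the Fubini--Study form, so it extends to a K\"ahler form on $X$. All gradients, lengths and distances in $X$ refer to this metric.

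\section{Main theorems of the chapter}

Fix $R_1$ so large that $\varphi$ has no critical points on $E=\{\varphi\geq R_1\}$. Cover $D$ by finitely many open coordinate polydiscs $B_1,\ldots,B_s\subset X$ such that
$$D\cap B_j=\{w_1\cdots w_{m_j}=0\},\qquad B_j^*:=B_j\setminus D\subset E .$$
Then $B_j^*$ is connected, and $\pi_1(B_j^*)\cong\Z^{m_j}$ is generated by the loops around the branches of $D$.

\begin{Th}[closed orbits]\label{closed}
Let $b>0$. For all sufficiently large $R$, every closed Reeb orbit on $\Sigma_R$ of action at most $b$ lies in one of the sets $B_j^*$.
\end{Th}

For trajectories which are not closed we need a way to compare their ends. Let $Q$ be a closed connected manifold with base point $q$, and let $p:E\to Q$ be a smooth map. We denote by
$$H_j=p_*\pi_1(B_j^*)\subset\pi_1(Q,q)$$
the \emph{local subgroups}. They are abelian, and they are defined up to conjugacy.

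\begin{Def}
An element $g\in\pi_1(Q,q)$ is \emph{persistent} if there is $b>0$ with the following property. For arbitrarily large $R$, some Reeb trajectory on $\Sigma_R$ of action at most $b$ is mapped by $p$ to a loop at $q$ in the class $g$.
\end{Def}

\begin{Th}[chords]\label{chords}
Suppose that $p$ is constant along the gradient lines of $\varphi$. Then the persistent elements lie in a finite union of cosets of conjugates of the groups $H_j$.
\end{Th}

Note that $b$ is allowed to depend on $g$ in an arbitrary way.

\section{The gradient at infinity and the proofs of the theorems}

\begin{Lem}\label{gradient}
There are $c,\delta>0$ such that $|\nabla\varphi|\geq c\,e^{\delta\varphi}$ on $E$.
\end{Lem}

\begin{proof}
Near a point of $D$ choose coordinates $w$ in which
$$\varphi=-2\sum_{i=1}^m a_i\log|w_i|+\psi ,$$
with $\psi$ smooth. Shrink the chart so that $|w_i|<1$, the functions $\psi$ and $|d\psi|$ are bounded, and the metric is comparable to the Euclidean one. Let $r=\min_{i\leq m}|w_i|$ and $a=\sum_{i\leq m}a_i$. We have $\partial\varphi/\partial w_i=-a_i/w_i+O(1)$ for $i\leq m$. After shrinking again, this gives $|\nabla\varphi|\geq c_1/r$ with $c_1>0$. On the other hand $\varphi\leq 2a\log(1/r)+O(1)$. Hence $|\nabla\varphi|\geq c_2e^{\varphi/2a}$ in this chart, with $c_2>0$.

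Finitely many such charts cover $D$. The remaining part of $E$ is compact and contains no critical points.
\end{proof}

\begin{Cor}\label{estimates}
Let $R\geq R_1$.
\begin{enumerate}
\item A Reeb trajectory on $\Sigma_R$ of action at most $b$ has length at most $b\,c^{-1}e^{-\delta R}$.
\item A segment of a gradient line in $\{\varphi\geq R\}$ has length at most $(c\delta)^{-1}e^{-\delta R}$.
\item There is $\tau$, independent of $R$, such that the gradient flow takes every point of $\Sigma_{R_1}$ to $\Sigma_R$ in time less than $\tau$.
\end{enumerate}
\end{Cor}

\begin{proof}
By (\ref{fields}) the Reeb field has norm $1/|\nabla\varphi|$, which gives the first statement. Along a gradient line, the length element is $d\varphi/|\nabla\varphi|$ and the time element is $d\varphi/|\nabla\varphi|^2$. Integration gives the other two statements, with $\tau=\int_{R_1}^\infty c^{-2}e^{-2\delta u}\,du$.
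\end{proof}

For $\varepsilon>0$ consider the compact sets
$$B_j(\varepsilon)=\{x\in X \mid \dist(x,X\setminus B_j)\geq\varepsilon\}\subset B_j .$$
Fix $\varepsilon$ so small that the interiors of the sets $B_j(2\varepsilon)$ still cover $D$. Then fix $R_0\geq R_1$ so large that
$$\{\varphi\geq R_0\}\subset\bigcup_j B_j(2\varepsilon)\qquad\text{and}\qquad (c\delta)^{-1}e^{-\delta R_0}<\varepsilon/3 .$$
These choices do not depend on any bound for the action.

\begin{proof}[Proof of Theorem \ref{closed}]
Take $R\geq R_0$ with $b\,c^{-1}e^{-\delta R}<\varepsilon$. The orbit passes through some $B_j(2\varepsilon)$ and has length less than $\varepsilon$. So it lies in $B_j$, and it avoids $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chords}]
We first construct the cosets. The set
$$K_j=B_j(\varepsilon)\cap\Sigma_{R_0}\cap p^{-1}(q)$$
is a compact subset of $B_j^*$. We ignore the indices for which it is empty. For the others, choose $y_j\in K_j$ and take $H_j=p_*\pi_1(B_j^*,y_j)$.

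Cover $K_j$ by finitely many coordinate balls with compact closure in $B_j^*$, and join $y_j$ to their centres by fixed smooth paths in $B_j^*$. Adding a radial segment, we get for each $x\in K_j$ a path $e_x$ in $B_j^*$ from $y_j$ to $x$. These paths have bounded length and lie in a fixed compact subset of $B_j^*$. So the loops $p\circ e_x$ have bounded length for a fixed Riemannian metric on $Q$. Therefore their classes form a \emph{finite} set $U_j\subset\pi_1(Q,q)$.

If $\sigma$ is any path in $B_j^*$ from $x\in K_j$ to $x'\in K_j$, then $e_x\,\sigma\,e_{x'}^{-1}$ is a loop in $B_j^*$ at $y_j$. Hence
\begin{equation}\label{cosets}
[p\circ\sigma]\in\bigcup_{u,v\in U_j}u^{-1}H_jv=\bigcup_{u,v\in U_j}(u^{-1}v)(v^{-1}H_jv).
\end{equation}

Now let $g$ be persistent. By Corollary \ref{estimates}(1), for some $R>R_0$ it is represented by a Reeb trajectory on $\Sigma_R$ of length less than $\varepsilon/3$. From its two ends, follow the gradient lines down to points $x,x'\in\Sigma_{R_0}$. Let $\sigma$ be the path which goes up from $x$, runs along the trajectory, and comes down to $x'$. Since $p$ is constant on gradient lines, we have $p(x)=p(x')=q$ and $[p\circ\sigma]=g$.

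By Corollary \ref{estimates}(2), the path $\sigma$ has length less than $\varepsilon$. Choose $j$ with $x\in B_j(2\varepsilon)$. Then $\sigma$ lies in $B_j(\varepsilon)\setminus D$, and in particular $x,x'\in K_j$. So $g$ belongs to one of the finitely many cosets (\ref{cosets}).
\end{proof}

\chapter{Fundamental groups of manifolds with affine cotangent bundle}

\section{Preliminaries from Floer theory and group theory}

\subsection{Reeb trajectories of bounded action}

The completion $\widehat W$ of a Liouville domain contains the cylinder $(0,\infty)\times\partial W$. We call a compact domain $V\subset\widehat W$ \emph{starshaped} if it is bounded by the graph of a smooth positive function on $\partial W$. We consider two situations.

\begin{itemize}
\item[(i)] $\widehat W$ is symplectomorphic to $T^*Q$, and $\gamma$ is a nontrivial free homotopy class of loops in $\widehat W$. A \emph{$\gamma$-trajectory} on $\partial V$ is a closed Reeb orbit in this class.
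\item[(ii)] $\widehat W=T^*Q$ with its canonical Liouville form, and $\gamma\in\pi_1(Q,q)$ is nontrivial. A \emph{$\gamma$-trajectory} on $\partial V$ is a Reeb trajectory with both ends in $T_q^*Q$ whose projection to $Q$ represents $\gamma$.
\end{itemize}

Let $F^b_\gamma(V)$, for $0<b\leq\infty$, be the summand of class $\gamma$ in Floer homology with action less than $b$ and coefficients in $\Z/2$. In situation (i) we mean symplectic homology. In situation (ii) we mean wrapped Floer homology of the fibre $T_q^*Q$. We need only the following standard properties.

\begin{Th}\label{floer}
In both situations:
\begin{enumerate}
\item $F^\infty_\gamma(V)$ is the direct limit of the spaces $F^b_\gamma(V)$ with $b<\infty$.
\item If $\partial V$ carries no $\gamma$-trajectory of action at most $b$, then $F^b_\gamma(V)=0$.
\item For starshaped domains $V\subset \operatorname{int}V'$ there are maps $F^b_\gamma(V')\to F^b_\gamma(V)$. They commute with the maps which increase $b$, and they are isomorphisms for $b=\infty$.
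\item $F^\infty_\gamma(V)\neq0$.
\end{enumerate}
\end{Th}

For (1)--(3) see \cite{V,Se,AbS}. Property (4) follows from the isomorphism of Viterbo and Abbondandolo--Schwarz \cite{AS}. It identifies $F^\infty_\gamma$ with the homology of the component $\gamma$ of the free, respectively based, loop space of $Q$. In situation (i) one also uses that symplectic homology is invariant under symplectomorphisms of completions (cf.\ \cite{M1} and \cite[Lemma 11.2]{CE}).

The next statement is a form of the comparison argument used by Macarini and Schlenk \cite{MS}.

\begin{Cor}\label{bounded}
For a starshaped domain $V'$ and a class $\gamma$ as above, there is $b<\infty$ such that the boundary of every starshaped $V\subset\operatorname{int}V'$ carries a $\gamma$-trajectory of action at most $b$.
\end{Cor}

\begin{proof}
By (1) and (4), the map $F^b_\gamma(V')\to F^\infty_\gamma(V')$ is nonzero for some $b<\infty$. By (3), its composition with the isomorphism $F^\infty_\gamma(V')\to F^\infty_\gamma(V)$ factors through $F^b_\gamma(V)$. So this space is nonzero, and we apply (2).
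\end{proof}

We will also use the following consequence of McLean's bound for the growth rate of wrapped Floer cohomology.

\begin{Th}[McLean \cite{M2}]\label{mclean}
If $Q$ is a closed oriented manifold and $T^*Q$ is symplectomorphic to a smooth affine variety, then $\pi_1(Q)$ has polynomial growth.
\end{Th}

The orientation is not essential. A finite cover of $A$ is a smooth affine variety, and the pull-back of $|z|^2/4$ is admissible on it. By Lemma \ref{indep}, condition (S) therefore passes to finite covers of $Q$, and in particular to the orientation cover.

\subsection{Coverings of groups}

\begin{Lem}[B.~H.~Neumann \cite{N}]\label{neumann}
If a group is a union of finitely many cosets of subgroups, then one of these subgroups has finite index.
\end{Lem}

\begin{Lem}\label{nilpotent}
Let $G$ be a finitely generated virtually nilpotent group. Suppose that every conjugacy class of $G$ meets one of the subgroups $H_1,\ldots,H_s$. Then some $H_j$ has finite index.
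\end{Lem}

\begin{proof}
Let $N\subset G$ be a normal nilpotent subgroup of finite index, and let $t$ run over representatives of its cosets. Every element of $N$ is conjugate, by an element of $N$, into one of the finitely many groups $N\cap tH_jt^{-1}$. So the images of these groups cover $N^{ab}=N/[N,N]$. By Lemma \ref{neumann}, one of the groups, say $H$, has an image $\overline H$ of finite index in $N^{ab}$.

Let $N=N_1\supset N_2\supset\cdots$ be the lower central series. Iterated commutators define surjections $(N^{ab})^{\otimes i}\to N_i/N_{i+1}$. The image of $H\cap N_i$ in $N_i/N_{i+1}$ contains the image of $\overline H^{\otimes i}$. This has finite index, because $N^{ab}$ is finitely generated. Since the series terminates, $H$ has finite index in $N$.
\end{proof}

\section{The main theorem}

We keep the notation of Chapter 2 and prove Theorem \ref{main} in a more precise form.

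\begin{Th}\label{precise}
Suppose that $Q$ satisfies \textup{(S)} or \textup{(C)}, and let $p:E\to Q$ be the map induced by the bundle projection, as defined in the proof. Then one of the local subgroups $H_j$ has finite index in $\pi_1(Q)$.
\end{Th}

\begin{proof}
Put $W=\{\varphi\leq R_1\}$. By (\ref{fields}), the gradient flow of $\varphi$ is the Liouville flow. It therefore gives an embedding
$$\iota:E\to[1,\infty)\times\Sigma_{R_1}$$
which preserves the Liouville forms: the point reached from $x\in\Sigma_{R_1}$ in time $t$ goes to $(e^t,x)$. Each $\iota(\Sigma_R)$ is a graph over $\Sigma_{R_1}$, and $\iota$ preserves Reeb trajectories and their actions. By Corollary \ref{estimates}(3),
\begin{equation}\label{box}
\iota(E)\subset[1,e^\tau)\times\Sigma_{R_1}.
\end{equation}

\emph{Case} (C). By Lemma \ref{indep} there is a contactomorphism $\Sigma_{R_1}\to S^*Q$. Composing it with the fibrewise antipodal map if necessary, we may assume that it preserves the coorientation. It then extends to an isomorphism, preserving the Liouville forms, between $(0,\infty)\times\Sigma_{R_1}$ and the complement of the zero section in $T^*Q$. Let $p$ be the composition of $\iota$, this isomorphism, and the projection to $Q$. Gradient lines go into rays in the cotangent fibres, so $p$ is constant along them.

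The image of each $\Sigma_R$ bounds a starshaped domain in $T^*Q$. By (\ref{box}), all these domains lie in the interior of a single starshaped domain. Corollary \ref{bounded} in situation (ii) now says that every nontrivial element of $\pi_1(Q,q)$ is persistent. By Theorem \ref{chords}, the group $\pi_1(Q,q)$ is a finite union of cosets of conjugates of the $H_j$; we add $H_1$ itself to cover the identity. Lemma \ref{neumann} gives the result.

\emph{Case} (S). By Lemma \ref{indep} there is a symplectomorphism $\widehat W\to T^*Q$. Let $p$ be the composition of $\iota:E\to\widehat W$, this symplectomorphism, and the projection to $Q$. Free homotopy classes of loops in $\widehat W$ correspond to conjugacy classes in $\pi_1(Q)$.

Let $\gamma$ be a nontrivial class. By (\ref{box}) and Corollary \ref{bounded} in situation (i), there is $b$ such that every $\Sigma_R$ carries a closed Reeb orbit of action at most $b$ in the class $\gamma$. By Theorem \ref{closed}, for large $R$ this orbit lies in some $B_j^*$. So $\gamma$ meets $H_j$. Thus every conjugacy class meets one of $H_1,\ldots,H_s$.

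By Theorem \ref{mclean} the group $\pi_1(Q)$ has polynomial growth, so it is virtually nilpotent by Gromov's theorem \cite{Gr}. Lemma \ref{nilpotent} gives the result.
\end{proof}

Since $H_j$ is a quotient of $\Z^{m_j}$, Theorem \ref{main} follows. We also see that the rank of the abelian subgroup is at most the largest number of components of $D$ through one point. There is a consequence for the variety as well.

\begin{Cor}
If a smooth affine variety is symplectomorphic to the cotangent bundle of a closed manifold, then each of its smooth projective compactifications has finite fundamental group.
\end{Cor}

\begin{proof}
The fundamental group is a birational invariant of smooth projective varieties, so it is enough to consider $X$. The map $\iota$, extended by the identity of $W$, is a homotopy equivalence $A\to\widehat W$. So by Theorem \ref{precise} the image of some $\pi_1(B_j^*)$ has finite index in $\pi_1(A)$. The map $\pi_1(A)\to\pi_1(X)$ is onto, and it kills this image because $B_j$ is contractible.
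\end{proof}

\section{Complexified compact groups and the realization of virtually abelian groups}

We first recall how the cotangent bundle of a compact group is identified with its complexification. Let $V$ be a Hermitian vector space and $K\subset SU(V)$ a closed connected subgroup with Lie algebra $\kk$. Its complexification $K_\C\subset SL(V)$ is a closed subvariety of $\End(V)$, and $\rho(g)=\tr(g^*g)$ is an admissible function on it. Each $g\in K_\C$ is uniquely $k\exp(i\xi)$ with $k\in K$ and $\xi\in\kk$.

\begin{Prop}\label{polar}
There is a diffeomorphism $K_\C\to T^*K$ which takes $k\exp(i\kk)$ to $T^*_kK$ and identifies $-d^c\rho$ with the canonical Liouville form.
\end{Prop}

\begin{proof}
The antiholomorphic involution $g\mapsto g^*$ preserves $\rho$, so it changes the sign of $d^c\rho$. It fixes $\exp(i\kk)$ pointwise, hence $d^c\rho$ restricts to zero on this submanifold. By left $K$-invariance,
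$$-d^c\rho=\langle\mu(\xi),k^{-1}dk\rangle$$
for some map $\mu:\kk\to\kk^*$. For $\eta\in\kk$ we compute
$$\langle\mu(\xi),\eta\rangle=-\frac{d}{dt}\Big|_{t=0}\rho\big(e^{it\eta}e^{i\xi}\big)=-2\tr\big(i\eta\,e^{2i\xi}\big).$$
Thus $\mu=-du$, where $u(\xi)=\tr e^{2i\xi}$. The function $u$ has positive definite Hessian. It grows faster than linearly, because the Hermitian matrices $i\xi$ have trace zero. So $\mu$ is a diffeomorphism, and $(k,\xi)\mapsto(k,\mu(\xi))$ is the required map to $K\times\kk^*=T^*K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
We use quotients of the kind familiar from nonnegative curvature (cf.\ \cite{W}). Let $\Gamma$ be finitely generated and virtually abelian. Choose a normal subgroup $\Lambda\cong\Z^l$ of finite index, and put $\Phi=\Gamma/\Lambda$. Since $H^2(\Phi,\Lambda\otimes\R)=0$, the translation action of $\Lambda$ on $\R^l=\Lambda\otimes\R$ extends to an affine action of $\Gamma$. So $\Phi$ acts on the torus $T=\R^l/\Lambda$ by maps $t\mapsto c_f\cdot f(t)$. Here $c_f\in T$, and $t\mapsto f(t)$ is the automorphism induced by conjugation.

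Choose an embedding $\nu:\Phi\to SU(m)$ with $m\geq2$, and let $\Phi$ act on $SU(m)$ by left multiplication. The diagonal action on $K=T\times SU(m)$ is free. The quotient
$$Q=K/\Phi=(\R^l\times SU(m))/\Gamma$$
is a closed manifold with fundamental group $\Gamma$.

Embed the compact group $(T\rtimes\Phi)\times SU(m)$, whose identity component is $K$, into some $SU(V)$. Then $f\in\Phi$ acts on $K$ by
$$k\mapsto \alpha_f\,k\,\beta_f^{-1},\qquad \alpha_f=(c_ff,\nu(f)),\quad \beta_f=(f,1).$$
The same formula defines an algebraic action on $K_\C$ which preserves $\rho$. It is free, since it is free on the factor $SL(m,\C)$. As $\beta_f$ normalizes $K$, it permutes the submanifolds $k\exp(i\kk)$ according to the action on $K$.

Under Proposition \ref{polar}, this action covers the action on $K$ and preserves the canonical form. So it is the cotangent lift. Hence $A=K_\C/\Phi$ is a smooth affine variety, $\rho$ descends to an admissible function on it, and $(A,-d^c\rho)$ is $T^*Q$ with its canonical form.

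By (\ref{fields}), the gradient of $\rho$ is the radial field of $T^*Q$. Since $\rho$ is proper, its large sublevel sets are starshaped. So their boundaries are contactomorphic to $S^*Q$ and their completions are $T^*Q$. By Lemma \ref{indep}, both (S) and (C) hold.
\end{proof}

\section{The example of the Heisenberg manifolds}

\begin{proof}[Proof of Theorem \ref{example}]
The group $\pi_1(Q)=\pi_1(N_e)$ is a lattice in the three-dimensional Heisenberg group, so it is not virtually abelian. By Theorem \ref{main}, neither (S) nor (C) holds.

It remains to construct the affine variety. Let $C$ be an elliptic curve and $L$ a line bundle of degree $-|e|$ on it. A nonzero class in $H^1(C,L)$ defines a torsor $Y\to C$ under $L$, and a non-split extension
$$0\to\mathcal O_C\to\mathcal V\to L^{-1}\to0 .$$
A quotient line bundle of $\mathcal V$ of degree at most zero would split this sequence. So all nonzero quotient bundles of $\mathcal V$ have positive degree, and $\mathcal V$ is ample by Hartshorne's criterion \cite{Ha}. The torsor $Y$ is the complement of the ample divisor in $\mathbb P(\mathcal V)$ defined by the section $\mathcal O_C\to\mathcal V$. Hence $Y$ is affine.

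Let $P$ be the complement of the zero section in $L$. It is diffeomorphic to $N_e\times\R$. The fibre product $Y\times_CP$ is a $\C^*$-bundle over $Y$, so it is a smooth affine variety. Over $P$ it is a torsor under the pull-back of $L$, which is a trivial line bundle. So it is diffeomorphic to $P\times\C\cong N_e\times\R^3$. This is $T^*N_e$, since $N_e$ is parallelizable. The product of this variety with the affine quadric of dimension $m$ is diffeomorphic to $T^*Q$.
\end{proof}

In these examples $\pi_1(N_e)$ has growth of degree $4$, and the homology of the based loop space of $S^m$ grows linearly. So the based loop space homology of $Q$, filtered by length, grows polynomially with degree $5\leq\dim Q$. Its growth rate is the same as for $T^4\times S^m$, whose cotangent bundle is affine.

\end{document}
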